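\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sgn}{sgn}

\title[The sharp vector-valued range for $BHT$]{The Sharp Range of Multiple Vector-Valued Inequalities for the Bilinear Hilbert Transform}
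\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the H\"older exponents for which the bilinear Hilbert transform extends to iterated Lebesgue spaces, Banach or quasi-Banach. Suppose that all input exponents exceed $1$ and that the target is $L^{r^0}(\R;L^{r^1}(\cdots L^{r^n}))$, with finite exponents. Then the extension is bounded if and only if $1/r^j<1+1/r^i$ whenever $0\le i<j\le n$. In particular, there is no restriction when the target is a Banach space. As an application, we find the exact range of mixed norm estimates for $BHT\otimes\Pi$ with finite exponents.
\end{abstract}

\maketitle

\section{Introduction}

This paper takes up the problem studied by Benea and Muscalu in \cite{BM1,BM2}. For the bilinear Hilbert transform
\[
BHT(f,g)(x)=p.v.\int_\R f(x-t)g(x+t)\frac{dt}{t},
\]
their helicoidal method gives vector-valued inequalities of depth $n$:
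\begin{equation}\label{eq:vv}
BHT:L^p(\R;L^{R_1})\times L^q(\R;L^{R_2})\to L^s(\R;L^R).
\end{equation}
Here $R_k=(r_k^1,\dots,r_k^n)$, $R=(r^1,\dots,r^n)$, and $L^R=L^{r^1}(\mathcal W_1;\cdots L^{r^n}(\mathcal W_n))$ for $\sigma$-finite measure spaces $\mathcal W_i$. We regard the spatial variable as level $0$ and write $(r_1^0,r_2^0,r^0)=(p,q,s)$. The standing assumptions are
\begin{equation}\label{eq:holder}
1<r_1^i,r_2^i\le\infty,\qquad \frac1{r^i}=\frac1{r_1^i}+\frac1{r_2^i}>0\qquad(0\le i\le n).
\end{equation}
We also put $1/r_3^i=1-1/r^i$, which may be negative.

For paraproducts, \eqref{eq:holder} is sufficient \cite[Theorem 4]{BM2}. For $BHT$ and $n=1$, \cite[Theorem 5]{BM2} requires in addition
\begin{equation}\label{eq:old}
\sum_{k=1}^3\max\Big(\frac12,\frac1{r_k^0},\frac1{r_k^1}\Big)<2,
\end{equation}
and at larger depth \cite[Theorem 6]{BM2} imposes this on several pairs of levels. The first vector-valued estimates were due to Silva \cite{S}. Later approaches use sparse domination and extrapolation \cite{CDO,BM3,CM,N,LN}, or apply to $u_k$-intermediate UMD spaces with $\sum 1/u_k>1$ \cite{AU,DLMV}. In the scalar case, the Lacey--Thiele restriction $s>2/3$ \cite{LT} has recently been removed by Alves and Grafakos \cite{AG}, by Cao, Yang, Yuan and Zhao \cite{CYYZ}, and by Lie \cite{Lie}.

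The usual passage from scalar to vector-valued estimates has a limitation of its own. It needs a sparse bound with exponents $p_k$ such that $1/p_k>1/r_k^i$ at every level. Testing on three short intervals in arithmetic progression forces $\sum 1/p_k\le2$. So this route cannot go beyond
\begin{equation}\label{eq:barrier}
\sum_{k=1}^3\max\Big(0,\frac1{r_k^0},\dots,\frac1{r_k^n}\Big)<2.
\end{equation}
The true range is larger, and it depends only on the target space.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:holder}. Then \eqref{eq:vv} holds for all $\sigma$-finite measure spaces if and only if
\begin{equation}\label{eq:sharp}
\frac1{r^j}<1+\frac1{r^i}\qquad\text{for all }0\le i<j\le n.
\end{equation}
If \eqref{eq:sharp} fails, then \eqref{eq:vv} fails for sequence spaces.
\end{theorem}

At depth one, the only condition is $1/r<1+1/s$, which is automatic if $r\ge1$ or $s\le1$. At any depth, \eqref{eq:sharp} is automatic if $L^R$ is a Banach space. For example, we obtain
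\begin{gather*}
L^{8/7}(\ell^{10})\times L^{8/7}(\ell^{10})\to L^{4/7}(\ell^5),\\
L^{5/4}(\ell^{10}(\ell^{10}))\times L^{10}(\ell^{5/4}(\ell^{10}))\to L^{10/9}(\ell^{10/9}(\ell^5)).
\end{gather*}
Both violate \eqref{eq:old} and \eqref{eq:barrier}, and neither is covered by \cite{AU,DLMV}. The case $n=0$ is the scalar theorem of \cite{AG,CYYZ,Lie}, which we do not use.

The main step is a sparse estimate whose exponents are unrelated to those of the inner spaces. Write $\av{F}_{p,I}=(|I|^{-1}\int_I|F|^p)^{1/p}$ and
\[
M_{\vec p}(F_1,F_2,F_3)(x)=\sup_{I\ni x}\prod_j\av{F_j}_{p_j,I}.
\]
Call $\vec p=(p_1,p_2,p_3)$ \emph{admissible} if $1<p_j<\infty$ and $\sum1/p_j<2$.

\begin{theorem}\label{thm:sparse}
Suppose that $1<r_j^i\le\infty$ and $\sum_{j=1}^3 1/r_j^i=1$ for $1\le i\le n$. For every admissible $\vec p$,
\[
|\langle BHT(f_1,f_2),f_3\rangle|\lesssim\int_\R M_{\vec p}\big(\|f_1\|_{L^{R_1}},\|f_2\|_{L^{R_2}},\|f_3\|_{L^{R_3}}\big)\,dx.
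\]
\end{theorem}

As in \cite{BM2}, multiple vector-valued inequalities lead to mixed norm estimates. Let $BHT$ act in $x$ and a classical paraproduct $\Pi$ act in $y$.

\begin{theorem}\label{thm:mixed}
Let $1<p_i,q_i<\infty$ and $1/s_i=1/p_i+1/q_i$. The estimate
\[
BHT\otimes\Pi:L_x^{p_1}L_y^{p_2}\times L_x^{q_1}L_y^{q_2}\to L_x^{s_1}L_y^{s_2}
\]
holds for all classical paraproducts if and only if $1/s_2<1+1/s_1$.
\end{theorem}

Like the helicoidal method, our proof is an induction on the depth for localized estimates. We run it for the triangular Hilbert form, which contains $BHT$ \cite{KTZ}, and we localize to arbitrary products of sets.

Several ingredients come from elsewhere. The cubic trace energy in Section \ref{sec:scalar} is from the work of OpenAI on the triangular Hilbert transform \cite{OAI}; see also \cite{LLWW}. We prove the local version that we need. Spread functions and the counting of bipartite graphs go back to Kelley and Meka \cite{KM} and to Kelley, Lovett and Meka \cite{KLM}. Related moment estimates appear in \cite{AG,CYYZ}, as do reductions to polynomially many scales by means of finite sets of frequencies. We also use a dichotomy of Bourgain--Guth type \cite{BG}, Petermichl's idea of averaging Haar functions, and Maurey's empirical method.

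Section \ref{sec:review} collects facts about mixed norms, and Section \ref{sec:layout} sets up the local estimates. Theorem \ref{thm:sparse} is proved in Sections \ref{sec:scalar}--\ref{sec:dim}, Theorem \ref{thm:main} in Section \ref{sec:quasi}, and Theorem \ref{thm:mixed} in Section \ref{sec:mixed}. The last section contains an interpolation argument.

\section{Mixed norm spaces: a brief review}\label{sec:review}

Theorems \ref{thm:main} and \ref{thm:sparse} are understood as inequalities for step functions. These are finite linear combinations of indicators of sets $I\times E_1\times\dots\times E_n$, with $I$ a bounded interval and $E_i$ of finite measure. For finite exponents, \eqref{eq:vv} extends by density. Absorbing the measures of the $E_i$ into the functions, we may assume that \emph{each $\mathcal W_i$ is a finite set with counting measure}. All constants must be independent of the cardinalities. We write $w=(w_1,\dots,w_n)$, and $M_\eta F=\sup_{I\ni x}\av F_{\eta,I}$.

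We use three standard facts. For the first see \cite{BP}, and for the others \cite{RdF,HNVW}.

\emph{Factorization.} If three tuples of exponents satisfy $1/t_i=1/t_i'+1/t_i''$, every $\Phi\ge0$ factors as $\Phi'\Phi''$ with $\|\Phi\|_{\vec t}=\|\Phi'\|_{\vec t'}\|\Phi''\|_{\vec t''}$. The factors are products of powers of the partial norms of $\Phi$, so they are step functions if $\Phi$ is.

\emph{The Fefferman--Stein inequality.} $M_\eta$ is bounded on $L^{t_0}(\R;\ell^{t_1}(\cdots\ell^{t_n}))$ if $0<\eta<t_i<\infty$ for all $i$.

\emph{The Burkholder and Stein inequalities.} Let $(\E_k)$ be the conditional expectations of a filtration. In $L^{t_0}(\ell^{t_1}(\cdots\ell^{t_n}))$, with $1<t_i<\infty$,
\begin{equation}\label{eq:mart}
\Big\|\Big(\sum_k|\E_{k+1}f-\E_kf|^2\Big)^{\frac12}\Big\|\lesssim\|f\|,\qquad
\Big\|\Big(\sum_k|\E_kg_k|^2\Big)^{\frac12}\Big\|\lesssim\Big\|\Big(\sum_k|g_k|^2\Big)^{\frac12}\Big\|.
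\end{equation}

The next lemma, which allows infinite exponents, is also known; see \cite{N,LN}.

\begin{lemma}\label{lem:max}
Assume \eqref{eq:holder}, and let $0<p_k<r_k^i$ for $k=1,2$ and all $i$. For step functions $F,G$, the function $\Phi=\sup_{I\ni x}\av F_{p_1,I}\av G_{p_2,I}$ satisfies
$\|\Phi\|_{L^s(L^R)}\lesssim\|F\|_{L^p(L^{R_1})}\|G\|_{L^q(L^{R_2})}$.
\end{lemma}

\begin{proof}
The left side is finite, since $\Phi=O((1+|x|)^{-1/p_1-1/p_2})$. As $\Phi\ge\av F_{p_1,I}\av G_{p_2,I}$ on $I$,
\[
\Phi\le M_{p_1/(1-\delta)}(|F|^{1-\delta}\Phi^{\delta/2})\cdot M_{p_2/(1-\delta)}(|G|^{1-\delta}\Phi^{\delta/2}).
\]
For small $\delta>0$, the numbers $(1-\delta)/r_k^i+\delta/(2r^i)$ lie in $(0,(1-\delta)/p_k)$. Using them as reciprocal exponents in the H\"older and Fefferman--Stein inequalities gives $\|\Phi\|\lesssim(\|F\|\|G\|)^{1-\delta}\|\Phi\|^\delta$.
\end{proof}

\begin{proposition}\label{prop:interp}
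The set of tuples $(1/r_1^i,1/r_2^i)_{0\le i\le n}$ satisfying \eqref{eq:holder} and \eqref{eq:vv} is convex.
\end{proposition}

The classical proof is recalled in Section \ref{sec:interp}.

\section{Definitions and an outline of the proof}\label{sec:layout}

\subsection{Definitions}
We use the nested triadic grid $\cD=\{3^k[m-\frac12,m+\frac12):k,m\in\mathbb Z\}$. Dilates $aI$ are concentric. Let $h=\one_{[1/6,1/2)}-\one_{[-1/2,-1/6)}$, and let $h_J(x)=h((x-c)/|J|)$ for any interval $J$ with center $c$. For scalar functions, put
\[
\Lambda_{c,\ell}(f_1,f_2,f_3)=\int_{\R^3}f_1(c-\ell(2x+y))f_2(c+\ell(y+2z))f_3(c+\ell(z-x))\,h(x)h(y)h(z)\,dxdydz,
\]
and for $I\in\cD$,
\[
\lambda_I=\int_I|\Lambda_{c,|I|}|\,dc,\qquad
\pi_I(f_1,f_2,f_3)=\frac1{|I|}\int_I\int_{|t|\le|I|}|f_1(x-t)f_2(x+t)f_3(x)|\,dtdx.
\]
Both are subadditive in each function and depend only on the restrictions to $4I$. For vector-valued functions we sum them over $w$.

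In Sections \ref{sec:layout}--\ref{sec:dim}, $X_j=\ell^{r_j^1}(\cdots\ell^{r_j^n})$, where $1\le r_j^i\le\infty$ and $\sum_j1/r_j^i=1$. We abbreviate the function $x\mapsto\|f_j(x)\|_{X_j}$ to $\|f_j\|$. For a finite collection $\cI\subset\cD$ of subintervals of $I_0\in\cD$, let
\[
\size^p_\cI F=\sup\{\av F_{p,J}:J\text{ is an interval containing some }I\in\cI\}.
\]
Our local estimate involves a parameter $L\ge2$:
\begin{equation}\label{eq:local}
\sum_{I\in\cI}\lambda_I(f_1,f_2,f_3)\lesssim L^\epsilon|I_0|\prod_{j=1}^3\size_\cI^{p_j}\|f_j\|.
\end{equation}
It is always asserted for all admissible $\vec p$ and all $\epsilon>0$. The constant depends only on these, on $n$, and on the $r_j^i$. Each hypothesis involving $L$ will remain true when $L$ increases.

Put $I^*=243I$, and write $I\preceq J$ if $I^*\subset J^*$. The \emph{height} of a collection is the largest cardinality of a chain in it.

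\subsection{Some technical reductions}

\begin{lemma}\label{lem:restricted}
To prove \eqref{eq:local}, it suffices to prove either of the following, for all admissible $\vec p$ and $\epsilon>0$.
\begin{itemize}
\item[(a)] If $\|f_j\|\le\one_{E_j}$ and $\delta_j=\size^1_\cI\one_{E_j}$, the left side is $\lesssim L^\epsilon|I_0|\prod\delta_j^{1/p_j}$.
\item[(b)] If $\|f_j\|\le L$ and $\size_\cI^{p_j}\|f_j\|\le1$, the left side is $\lesssim L^\epsilon|I_0|$.
\end{itemize}
\end{lemma}

\begin{proof}
The set of admissible triples is open. So (a) follows from (b), applied to $\delta_j^{-1/p_j}f_j$ with $L/(\delta_1\delta_2\delta_3)$ in place of $L$. Given (a), normalize the sizes to $1$ and split $f_j$ according to $\|f_j\|\sim2^k$. The $k$-th piece has $\delta_j\lesssim\min(1,2^{-kp_j})$. Apply (a) with slightly smaller exponents and sum the geometric series.
\end{proof}

\begin{lemma}\label{lem:sparse}
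If \eqref{eq:local} holds with $L=2$ for all $\cI$, then
\begin{equation}\label{eq:sparse}
\sum_{I\in\cD}\lambda_I(f_1,f_2,f_3)\lesssim\int M_{\vec p}(\|f_1\|,\|f_2\|,\|f_3\|).
\end{equation}
The right side also bounds $|\langle BHT(f_1,f_2),f_3\rangle|$ when $f_1,f_2$ are step functions and $f_3$ is bounded with compact support.
\end{lemma}

\begin{proof}
Any finite collection lies in some $I_0\in\cD$. Let
\[
E=\bigcup_j\{M_{p_j}(\one_{5I_0}\|f_j\|)>C\av{\|f_j\|}_{p_j,5I_0}\},
\]
with $C$ so large that $|E|\le|I_0|/2$. By \eqref{eq:local}, the intervals not contained in $E$ contribute $\lesssim\int_{I_0\setminus E}M_{\vec p}$. Iterating on the maximal remaining intervals proves \eqref{eq:sparse}.

The function $\Phi(t)=\int f_1(x-t)f_2(x+t)f_3(x)\,dx$ is Lipschitz with compact support, and
$\int\Lambda_{c,\ell}\,dc=\int\Phi(\ell t)\psi(t)\,dt$, where $\psi=h*h*h$. This function is odd and $\int_0^\infty\psi=-5/72$. Hence
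\[
\int_0^\infty\!\!\int_\R\Lambda_{c,\ell}\,dc\,\frac{d\ell}\ell=-\frac5{72}\langle BHT(f_1,f_2),f_3\rangle.
\]
Write $\ell=a3^k$ with $1\le a<3$, and apply \eqref{eq:sparse} to the functions $f_j(a\,\cdot)$.
\end{proof}

\subsection{Passing to the triangular form}\label{sec:lift}
Let $\PP$ be the plane $x+y+z=0$, with measure $dxdy$. A \emph{cube} is a product $Q=Q_1\times Q_2\times Q_3$ of intervals of $\cD$ of equal length $\ell(Q)$, with center in $\PP$. A \emph{face} is a projection onto a coordinate plane. Put $\tilde Q=81Q$, with sides $\tilde Q_j$, and write $Q\preceq Q'$ if $\tilde Q\subset\tilde Q'$. For a finite collection $\cQ$, height is defined as before, and
\[
\overline\cQ=\{Q:Q'\preceq Q\preceq Q''\text{ for some }Q',Q''\in\cQ\},\qquad
\sh\cQ=\PP\cap\bigcup_{Q\in\cQ}\tilde Q.
\]
Observe that
\begin{equation}\label{eq:geom}
30Q\cap30Q'\ne\emptyset,\quad\ell(Q)<\ell(Q')\quad\Longrightarrow\quad Q\prec Q'.
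\end{equation}
Thus, for an antichain in $\cQ$, the faces of the cubes $10Q$ have bounded overlap in each coordinate plane, and $\sum\ell(Q)^2\lesssim|\sh\cQ|$.

Given $c\in\PP$ and $\ell>0$, let $I\times J\times K$ have center $c$ and side $\ell$. Define
\[
\Lambda^\triangle_{c,\ell}=\ell^{-3}\!\int F(x,y)G(y,z)H(z,x)h_I(x)h_J(y)h_K(z),\qquad
\lambda_Q(F,G,H)=\int_{\PP\cap3Q}|\Lambda^\triangle_{c,\ell(Q)}|\,dc.
\]
We lift functions on the line by
\begin{equation}\label{eq:lift}
F(x,y)=f_1(-2x-y),\qquad G(y,z)=f_2(y+2z),\qquad H(z,x)=f_3(z-x).
\end{equation}
If $Q$ has center $c$, let $I(Q)\in\cD$ have center $c_3-c_1$ and length $\ell(Q)$. On $\tilde Q$, the three arguments in \eqref{eq:lift} lie in $I(Q)^*$, and the first one fills it, up to endpoints. In particular $Q\mapsto I(Q)$ preserves order. A change of variables gives
\[
\ell(Q)\lambda_{I(Q)}\le\lambda_Q,\qquad\ell(Q)\pi_{I(Q)}\le\ell(Q)^{-1}\int_{10Q}|FGH|.
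\]
We lift $\cI$ to $\cQ=\{Q:I(Q)\in\cI,\ |c_1|\le|I_0|\}$. Its height is at most that of $\cI$, and
\begin{equation}\label{eq:lifted}
|I_0|\sum_\cI\lambda_I\le\sum_\cQ\lambda_Q,\qquad|\sh\cQ|\lesssim|I_0|\,\Big|\bigcup_\cI I^*\Big|.
\end{equation}
The corresponding inequality holds for $\pi_I$.

\subsection{The method}
There are three stages. First we prove \eqref{eq:local} when the height of $\cI$ and all the cardinalities $|\mathcal W_i|$ are at most $L$. This is where the induction on $n$ takes place. Next we remove the restriction on the height: outside a collection of height $L^C$, the form reduces to martingale square functions. Finally we remove the restrictions on the $|\mathcal W_i|$ one at a time, by random sampling. At that point we may take $L=2$, and Lemma \ref{lem:sparse} gives Theorem \ref{thm:sparse}.

\section{Localized scalar estimates}\label{sec:scalar}

\subsection{An estimate by Schatten norms}
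The norm $\|F\|_{S^3}$ is the $\ell^3$ norm of the singular values of the integral operator with kernel $F$.

\begin{proposition}\label{prop:schatten}
Let $F,G,H$ be bounded. Suppose that for each $Q\in\overline\cQ$, their restrictions to the respective faces of $\tilde Q$ have $S^3$ norm at most $\ell(Q)$. Then $\sum_{Q\in\cQ}\lambda_Q(F,G,H)\lesssim|\sh\cQ|$.
\end{proposition}

\begin{proof}
By averaging over a fine grid, we may assume that $F,G,H$ are step functions. All operators below then have finite rank.

\emph{Step 1: matrix inequalities.} For a positive matrix $T$ with eigenvalues $t_i$, let $\phi(T)=\tr T^{3/2}$. In an eigenbasis, the second derivative of $\phi$ in a Hermitian direction $V$ is $\frac32q_T(V)$, where
\[
q_T(V)=\sum_{i,j}\frac{|V_{ij}|^2}{\sqrt{t_i}+\sqrt{t_j}}.
\]
Singular matrices are handled by adding $\epsilon\,\mathrm{Id}$ and letting $\epsilon\to0$. The form $q_T$ is that of the inverse of $V\mapsto\sqrt T V+V\sqrt T$. Since the square root is operator monotone, $q_T$ decreases as $T$ increases. Also $q_{aT}=a^{-1/2}q_T$.

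For $k=2,3$, let $\Delta(T_1,\dots,T_k)=\frac1k\sum\phi(T_i)-\phi(\frac1k\sum T_i)$. Taylor's formula at the mean and convexity give, respectively,
\begin{equation}\label{eq:gap}
\Delta(T_1,\dots,T_k)\gtrsim q_{T_1+\dots+T_k}(T_1-T_2),\qquad
\Delta(T_1,T_2)\le\tfrac32\Delta(T_1,T_2,T_3).
\end{equation}
We also have, for positive matrices,
\begin{equation}\label{eq:mixeddiff}
|\phi(A+B)+\phi(A'+B')-\phi(A+B')-\phi(A'+B)|\lesssim\Delta(A,A')+\Delta(B,B').
\end{equation}
Indeed, put $A_s=(1-s)A+sA'$ and define $B_t$ likewise. Write the left side as the integral of a mixed derivative at $A_s+B_t$. By Cauchy--Schwarz and monotonicity, that derivative is $\lesssim q_{A_s}(A'-A)+q_{B_t}(B'-B)$. Now use $q_{A_s}\le\min(s,1-s)^{-1/2}q_{A+A'}$ and \eqref{eq:gap}.

\emph{Step 2: one position and one scale.} Let $F_{IJ}:L^2(J)\to L^2(I)$ have kernel $(|I||J|)^{-1/2}F$, and define $G_{JK},H_{KI}$ likewise. With $Z=(F_{IJ},G_{JK}^*):L^2(J)\to L^2(I)\oplus L^2(K)$, put
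\[
e(I,J,K)=\phi(F_{IJ}^*F_{IJ}+G_{JK}G_{JK}^*)=\phi(ZZ^*).
\]
Denote the thirds of $I$ by $I_{-1},I_0,I_1$ in this proof, and similarly for $J,K$. The operator $ZZ^*$ is the mean of the corresponding operators for the $J_b$. Likewise, $F_{IJ}^*F_{IJ}$ is a mean over the $I_a$, and $G_{JK}G_{JK}^*$ is a mean over the $K_d$.

Let $I\times J\times K$ have center $c\in\PP$ and side $\ell$, and put
\[
D(c,\ell)=\frac13\sum_be(I,J_b,K)-e(I,J,K).
\]
Let $\alpha_i,\beta_j,\gamma_k$ be the nonzero singular values of $F_{IJ},G_{JK},H_{KI}$. Then
\[
\Lambda^\triangle_{c,\ell}=\tr(h_IF_{IJ}h_JG_{JK}h_KH_{KI})=\sum_{i,j,k}\alpha_i\beta_j\gamma_kU_{ij}V_{jk}W_{ki},
\]
where the contractions $U,V,W$ are the matrices of $h_J,h_K,h_I$ between the singular vectors. By \eqref{eq:gap} and the inequality $ZZ^*\le2(F_{IJ}F_{IJ}^*\oplus G_{JK}^*G_{JK})$,
\[
D\gtrsim q_{ZZ^*}(Zh_JZ^*)\gtrsim\sum_{i,j}\frac{\alpha_i^2\beta_j^2}{\alpha_i+\beta_j}|U_{ij}|^2.
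\]
Split the triple sum according to the largest of $\alpha_i,\beta_j,\gamma_k$, breaking ties in a fixed order. Since $V$ is a contraction, the part where $\alpha_i$ is largest is at most
\[
\sum_i\alpha_i\Big(\sum_{\beta_j\le\alpha_i}\beta_j^2|U_{ij}|^2+\sum_{\gamma_k\le\alpha_i}\gamma_k^2|W_{ki}|^2\Big).
\]
Thus $|\Lambda^\triangle_{c,\ell}|$ is bounded by a constant times the sum of $D$ and its two cyclic analogues.

\emph{Step 3: boundary terms.} For $\ell\in3^{\mathbb Z}$, let $\Omega_\ell$ be the union of the sets $\PP\cap3Q$ over $Q\in\overline\cQ$ of side $\ell$. Write $\int_\Omega=\sum_\ell\int_{\Omega_\ell}dc$. It remains to prove $\int_\Omega D\lesssim|\sh\cQ|$.

For $v\in\PP$ with $|v|_\infty\le1$,
\begin{equation}\label{eq:boundary}
\sum_\ell|\Omega_\ell\triangle(\Omega_\ell+\ell v)|+\sum_\ell|\Omega_\ell\triangle\Omega_{3\ell}|\lesssim|\sh\cQ|.
\end{equation}
To see this, fix $c$ and consider the smallest and largest sides of cubes $Q\in\overline\cQ$ with $c\in10Q$. At every scale strictly between them, all cubes with $c\in10Q$ belong to $\overline\cQ$, by \eqref{eq:geom}. So $c$ belongs to $O(1)$ of the symmetric differences, and these lie in $\sh\cQ$.

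Write $\varphi\equiv\varphi'$ if $\int_\Omega(\varphi-\varphi')=O(|\sh\cQ|)$. By hypothesis, all the energies that occur are $O(1)$ on the sets in \eqref{eq:boundary}. Hence, modulo $\equiv$, the function $e(I_a,J_b,K_d)$ depends only on $a+b+d$. Call it $E_{a+b+d}$. Moreover $e(I,J,K)\equiv E_0$.

\emph{Step 4: summation.} Convexity gives $e(I,J_b,K)\le\frac13\sum_ae(I_a,J_b,K_{-a})$. Therefore $3D$ is at most a function equivalent to
\[
E_1+E_{-1}-2E_0\equiv e(I_1,J_0,K_0)+e(I_0,J_0,K_{-1})-e(I_0,J_0,K_0)-e(I_1,J_0,K_{-1}).
\]
By \eqref{eq:mixeddiff} and \eqref{eq:gap}, the right side is bounded by a constant times
\begin{equation}\label{eq:alone}
\frac13\sum_ae^F(I_a,J_0)-e^F(I,J_0),\qquad\text{where }e^F(I,J)=\phi(F_{IJ}^*F_{IJ}),
\end{equation}
plus the analogous expression for $G$. The energy $e^F$ does not depend on $K$, so its two intervals may be shifted independently. Consequently,
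\[
e^F(I,J_0)\equiv\frac13\sum_be^F(I,J_b)\ge e^F(I,J)\equiv e^F(I_a,J_0).
\]
So the integral of \eqref{eq:alone} over $\Omega$ is $\lesssim|\sh\cQ|$. The same holds for $G$.
\end{proof}

\subsection{Spread functions}
On a product of two spaces of measure at most $1$, call $F\ge0$ \emph{$\kappa$-spread} if
\[
\int_{S_1\times S_2}F\,d\mu_1d\mu_2\le(\mu_1(S_1)\mu_2(S_2))^{1-\kappa}\qquad\text{for all }S_1,S_2.
\]
Here $0<\kappa<1$. The condition becomes stronger as $\kappa$ decreases.

\begin{lemma}\label{lem:spread}
\textup{(a)} Attach a space of measure at most $1$ to each vertex of a simple graph with $m$ edges, and a $\kappa$-spread function bounded by $L$ to each edge. The integral of the product of these functions is at most $L^{\kappa m^2}$.

\textup{(b)} If $|F|\le L$ and $|F|$ is $\kappa$-spread, then $\|F\|_{S^3}^3\le L^{1/d+4d\kappa}$ for every even $d\ge2$.
\end{lemma}

\begin{proof}
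(a) The layer cake formula and concavity give $\int F(x,y)a(x)b(y)\le(\int a\int b)^{1-\kappa}$ for $0\le a,b\le1$. Fix all variables except the two ends of one edge. The product over the other edges has the form $L^{m-1}a(x)b(y)$. By Jensen's inequality, the full integral is at most $L^{\kappa m}t^{1-\kappa}$, where $t$ is the integral with that edge deleted. Induct on $m$.

(b) Take a singular value decomposition $F=\sum\alpha_ia_i(x)\overline{b_i(y)}$. Put $A(x)=(\alpha_ia_i(x))_i$, $B(y)=(\alpha_ib_i(y))_i$ and $W(x,y)=\langle A(x),B(y)\rangle$. Then
\[
\sum\alpha_i^3=\int F\overline W\le\|F\|_{d'}\|W\|_d\le L^{1/d}\|W\|_d.
\]
Now $\|W\|_d^d$ is the inner product of $\int(A\otimes\bar A)^{\otimes d/2}$ and $\int(B\otimes\bar B)^{\otimes d/2}$. The first tensor has squared norm
\[
\iint\Big|\int F(x,y)\overline{F(x',y)}\,d\mu_2(y)\Big|^dd\mu_1(x)d\mu_1(x')\le L^{4d^2\kappa},
\]
by (a) for the graph $K_{2,d}$. The second tensor obeys the same bound.
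\end{proof}

\section{Multiple vector-valued inequalities of bounded height}\label{sec:height}

\subsection{A localization lemma}
Let $u_1(x),u_2(y),u_3(z)$ be bounded nonnegative weights, and write $u_j(S)=\int_Su_j$.

\begin{definition}
The weights are \emph{normalized} on $\cQ$ if $u_j(\tilde Q_j)\le\ell(Q)$ for all $Q\in\overline\cQ$. In that case, $F(x,y)\ge0$ is \emph{$\kappa$-spread} if, for each $Q\in\overline\cQ$, it is $\kappa$-spread on $\tilde Q_1\times\tilde Q_2$ for the measures $u_j/\ell(Q)$. It has \emph{bounded mass} if $\int_{\tilde Q_1\times\tilde Q_2}Fu_1u_2\le\ell(Q)^2$ for each $Q\in\cQ$. The same terms apply on the other two faces.
\end{definition}

Spread functions have bounded mass. If $0\le F\le L$ has bounded mass and $\Phi\ge0$ is supported in $\bigcup_\cQ\tilde Q_1\times\tilde Q_2$, then H\"older's inequality and summation over the maximal cubes give
\begin{equation}\label{eq:mass}
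\int F\Phi\,u_1u_2\lesssim L^{1/m}|\sh\cQ|^{1-1/m}\Big(\int\Phi^mu_1u_2\Big)^{1/m}.
\end{equation}

A \emph{restriction} of $(\cQ,u_1,u_2)$ consists of a subcollection $\cQ'$ and weights $u_j'=u_j\one_{S_j}/\sigma_j$, $j=1,2$, which are normalized on $\cQ'$. Here the $S_j$ are measurable sets and $0<\sigma_j\le1$. The next lemma shows that testing on spread functions, in all restrictions, controls high moments.

\begin{lemma}\label{lem:JN}
Let $m\ge2$ be an integer, $0<\kappa<1$, $\theta=\kappa/(2m)$ and $A\ge1$. Let $\cQ$ have height at most $L$, and let $u_1,u_2$ be normalized on it. For $Q\in\cQ$, let $T_Q$ be a function with values in a normed space, supported in $10Q_1\times10Q_2$, with $\|T_Q\|\le L^2$. Write $T_{\cQ'}=\sum_{\cQ'}T_Q$. Suppose that
\begin{equation}\label{eq:test}
\int\|T_{\cQ'}\|\Psi\,u_1'u_2'\le A(\sigma_1\sigma_2)^{-\theta}|\sh\cQ'|
\end{equation}
for every restriction and every $0\le\Psi\le L^{3m}$ which is $\kappa$-spread for it. Then
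\[
\int\|T_\cQ\|^mu_1u_2\lesssim_{m,\kappa}L^3A^m|\sh\cQ|.
\]
\end{lemma}

\begin{proof}
Call subcollections $\cQ_1,\dots,\cQ_k$ \emph{ordered} if, for $i<j$, no cube of $\cQ_j$ lies strictly above a cube of $\cQ_i$. Let $R\in\overline\cQ$ have side $\ell$, and suppose that no cube of these subcollections lies strictly above $R$. We claim that for $k\le m$, $S_j\subset\tilde R_j$ and $s_j=u_j(S_j)/\ell$,
\begin{equation}\label{eq:product}
\int_{S_1\times S_2}\prod_{i=1}^k\|T_{\cQ_i}\|\,u_1u_2\le(C_1A)^k\ell^2(s_1s_2)^{1-2k\theta},
\end{equation}
where $C_1=C_1(m,\kappa)$. This is trivial for $k=0$. Assume it for $k-1$, and let $s_1s_2>0$.

Discard the cubes of $\cQ_1$ for which $10Q_1\times10Q_2$ misses $S_1\times S_2$. The others have side at most $3\ell$, since otherwise they would lie strictly above $R$. For each of them, let $\sigma_j\le1$ be the least power of $2$ which is at least $s_j$ and at least
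\[
\max\{u_j(S_j\cap\tilde Q_j')/\ell(Q'):Q'\in\overline\cQ,\ Q'\succeq Q\}.
\]
Let $\cQ'$ be the class of cubes with given $\sigma_1,\sigma_2$, and put $\rho=\sigma_1\sigma_2$. With the weights $u_j'=u_j\one_{S_j}/\sigma_j$, this is a restriction. The $j$-th projection of $\sh\cQ'$ has length $\lesssim\ell s_j/\sigma_j$. This is clear if $\sigma_j<2s_j$, and otherwise it follows from the weak type $(1,1)$ inequality for $M_1(u_j\one_{S_j})$. So
\[
|\sh\cQ'|\lesssim\ell^2s_1s_2/\rho.
\]
Every $R'\in\overline{\cQ'}$ lies above a cube of $\cQ_1$. Hence no cube of $\cQ_2,\dots,\cQ_k$ lies strictly above $R'$, and the induction hypothesis applies in $R'$. Since $2(k-1)\theta\le\kappa$, it shows that
\[
\Psi=\rho^{2(k-1)\theta}(C_1A)^{1-k}\prod_{i=2}^k\|T_{\cQ_i}\|
\]
is $\kappa$-spread for the restriction. Also $\|T_{\cQ_i}\|\lesssim L^3$, so $\Psi\le L^{3m}$ if $C_1$ is large. By \eqref{eq:test} and $\rho\ge s_1s_2$, the contribution of $\cQ'$ to \eqref{eq:product} is
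\[
\lesssim A(C_1A)^{k-1}\ell^2(s_1s_2)^{1-(2k-1)\theta}.
\]
There are $\lesssim_\theta(s_1s_2)^{-\theta}$ classes, so \eqref{eq:product} follows.

Summing \eqref{eq:product} over the maximal cubes $R$ of $\cQ$ gives
\begin{equation}\label{eq:ordered}
\int\prod_{i=1}^m\|T_{\cQ_i}\|\,u_1u_2\lesssim A^m|\sh\cQ|
\end{equation}
for all ordered subcollections. By repeatedly removing the maximal cubes, divide $\cQ$ into at most $L$ antichains, called layers. Disjoint blocks of consecutive layers are ordered, and so are $m$ copies of one layer.

Put $\nu=\lceil L^{1/m}\rceil$. Let $B_j$ be the largest value of $\int\|T_{\cQ'}\|^mu_1u_2$ over blocks $\cQ'$ of at most $\nu^j$ consecutive layers. By \eqref{eq:ordered}, $B_0\lesssim A^m|\sh\cQ|$. For $a_1,\dots,a_\nu\ge0$, separating the $m-1$ largest terms from the rest gives
\[
\Big(\sum a_i\Big)^m\lesssim_m\sum a_i^m+\nu^m\sum_{i_1<\dots<i_m}a_{i_1}\cdots a_{i_m}.
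\]
Splitting a block into $\nu$ smaller ones, we get $B_j\lesssim\nu B_{j-1}+\nu^{2m}A^m|\sh\cQ|$. Thus $B_m\lesssim\nu^{3m}A^m|\sh\cQ|$, as required.
\end{proof}

\subsection{The induction}
For now, suppose that $|\mathcal W_i|\le L$ and that each $(r_1^i,r_2^i,r_3^i)$ is a permutation of $(1,\infty,\infty)$. Let $\cQ$ have height at most $L$, and let the three weights be normalized on it. We consider families of kernels $\mathcal K_{Q,w}(x,y,z)$ of either of two types, with $\ell=\ell(Q)$:
\begin{itemize}
\item[(i)] $\mathcal K_{Q,w}=\ell^{-3}\int_{\PP\cap3Q}\varepsilon_{Q,w}(c)h_I(x)h_J(y)h_K(z)\,dc$, with $|\varepsilon_{Q,w}|\le1/9$ and $I,J,K$ as in Section \ref{sec:lift};
\item[(ii)] $|\mathcal K_{Q,w}|\le\ell^{-1}\one_{10Q}\,c_{Q,w}$, where the $c_{Q,w}\ge0$ are functions of one fixed pair of variables and $\sum_Qc_{Q,w}\le1$.
\end{itemize}
In both cases $|\mathcal K_{Q,w}|\le\ell^{-1}\one_{10Q}$. For $F,G,H$ with values in $X_1,X_2,X_3$, put
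\[
T_Q(G,H)_w=\int\mathcal K_{Q,w}G_wH_wu_3\,dz,\qquad
\Lambda_\cQ(F,G,H)=\sum_w\int F_w\,T_\cQ(G,H)_w\,u_1u_2.
\]
We prove two coupled statements, with constants uniform in all these data.

\smallskip
$\cP(n)$: \emph{For every $\epsilon>0$ there is $\kappa>0$ such that $|\Lambda_\cQ(F,G,H)|\lesssim L^\epsilon|\sh\cQ|$ whenever $\|F\|,\|G\|,\|H\|$ are $\kappa$-spread and bounded by $L$.}

\smallskip
$\cP^*(n)$: \emph{For every $m\ge2$ there is $\theta>0$ such that $\int\|T_\cQ(G,H)\|_{X_1^*}^mu_1u_2\lesssim L^4|\sh\cQ|$ whenever $\|G\|,\|H\|$ are $\theta$-spread and bounded by $L$.}

\begin{proof}[Proof of $\cP(0)$]
For type (i), apply Proposition \ref{prop:schatten} to $u_1^{1/2}Fu_2^{1/2}$, $u_2^{1/2}Gu_3^{1/2}$ and $u_3^{1/2}Hu_1^{1/2}$. Lemma \ref{lem:spread}(b) gives the bound $L^{1/d+4d\kappa}|\sh\cQ|$.

For type (ii), by symmetry let the pair of variables be $(x,y)$. Then
\[
|T_\cQ(G,H)|\le\sup_Q\Phi_Q,\qquad\Phi_Q=\ell(Q)^{-1}\int\one_{10Q}|GH|u_3\,dz.
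\]
Lemma \ref{lem:spread}(a) gives $\int\Phi_Q^du_1u_2\le L^{4d^2\kappa}\ell(Q)^2$, and $\sum_\cQ\ell(Q)^2\lesssim L|\sh\cQ|$. By \eqref{eq:mass}, we obtain the bound $L^{2/d+4d\kappa}|\sh\cQ|$.

In both cases, choose $d$ large and then $\kappa$ small.
\end{proof}

\begin{proof}[Proof that $\cP(n)$ implies $\cP^*(n)$]
Take $\kappa$ from $\cP(n)$ with $\epsilon=1/(3m^2)$, and put $\theta=\kappa/(2m)$. For any restriction, $\sigma_2^\theta\|G\|$ and $\sigma_1^\theta\|H\|$ are $\theta$-spread, hence $\kappa$-spread. Given $\Psi$, choose $F$ with $\|F\|=\Psi$ which norms $T_{\cQ'}(G,H)$ pointwise. Applying $\cP(n)$ with $L^{3m}$ in place of $L$ gives \eqref{eq:test} with $A\lesssim L^{1/m}$. Now use Lemma \ref{lem:JN}.
\end{proof}

\begin{proof}[Proof that $\cP^*(n)$ implies $\cP(n+1)$]
By cyclic symmetry, assume that the outermost exponents are $(1,\infty,\infty)$. For each value of the outermost index $w_1$, the inner norms of $G_{w_1}$ and $H_{w_1}$ are at most $\|G\|$ and $\|H\|$. So $\cP^*(n)$ applies to each $w_1$. The norm in $X_1^*$ is a maximum over at most $L$ such values. Hence $\int\|T_\cQ(G,H)\|^m_{X_1^*}u_1u_2\lesssim L^5|\sh\cQ|$, and \eqref{eq:mass} gives the bound $L^{6/m}|\sh\cQ|$.
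\end{proof}

\subsection{Back to the line}

\begin{proposition}\label{prop:height}
If $\cI$ has height at most $L$ and $|\mathcal W_i|\le L$ for all $i$, then \eqref{eq:local} holds. It also holds with $\sum_I\pi_I(c_If_1,f_2,f_3)$ on the left, where $c_I(x,w)\ge0$ and $\sum_Ic_I\le1$. The factor $c_I$ may instead be placed on $f_2$ or on $f_3$.
\end{proposition}

\begin{proof}
Let $\|f_j\|\le\one_{E_j}$ and $\delta_j=\size_\cI^1\one_{E_j}>0$. Lift as in Section \ref{sec:lift}, and take $u_j\equiv1/81$. By \eqref{eq:lifted}, the sums in question are $\lesssim|I_0|^{-1}|\Lambda_\cQ(F,G,H)|$ for suitable kernels of type (i) or (ii). We claim that, for all such kernels,
\begin{equation}\label{eq:two}
|\Lambda_\cQ(F,G,H)|\lesssim\Big(\frac L{\delta_1\delta_2}\Big)^\epsilon\delta_1\delta_2|I_0|^2.
\end{equation}
For fixed kernels, the form is trilinear on the spaces $L^\infty(E_j;X_j)$. By the Riesz--Thorin theorem for mixed norms \cite{BP}, it suffices to treat the extreme exponents of the preceding subsection.

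Divide $F$ by $C\delta_1$ and $G$ by $C\delta_2$, and replace $L$ by $L/(\delta_1\delta_2)$. Then $\|G\|$ has bounded mass. Because of the special form \eqref{eq:lift},
\[
\int_{\tilde Q_1}\|F(x,y)\|u_1\,dx\le\ell(Q)\qquad\text{for every }Q\in\cQ,\ y\in\tilde Q_2.
\]
So $\|F\|$ has bounded mass for every restriction of $(\cQ,u_2,u_3)$. The function $\|H\|\le1$ is spread for every restriction. By $\cP^*(n)$ and \eqref{eq:mass}, the statement $\cP(n)$ remains true when $\|F\|\le L$ merely has bounded mass. As before, this verifies \eqref{eq:test} with $A\lesssim L^{1/m}$, now on the $(y,z)$ face and for the operator dual to $G$. Lemma \ref{lem:JN} and \eqref{eq:mass} then give \eqref{eq:two}.

The same argument works for the other two pairs of densities. For admissible $\vec p$, choose $1/p_j<\theta_j<1$ with $\sum\theta_j=2$. The geometric mean of $\delta_2\delta_3$, $\delta_1\delta_3$, $\delta_1\delta_2$ with weights $1-\theta_j$ is $\prod\delta_j^{\theta_j}$. This verifies Lemma \ref{lem:restricted}(a), whose proof applies equally to the sums of $\pi_I$.
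\end{proof}

\section{Collections of arbitrary height}\label{sec:scales}

\begin{proposition}\label{prop:scales}
If $|\mathcal W_i|\le L$ for all $i$, then \eqref{eq:local} holds for every $\cI$.
\end{proposition}

\begin{proof}
Replacing $1/r_j^i$ by $(1-\epsilon)/r_j^i+\epsilon/3$ changes the norms by at most $L^{n\epsilon}$. So assume $1<r_j^i<\infty$. We may also assume that $L$ is large and, by Lemma \ref{lem:restricted}, that $\|f_j\|\le L$.

Fix a smallest length $\ell_0\in3^{\mathbb Z}$. It suffices to prove the following: if $\av{\|f_j\|}_{p_j,5I_0}\le1$, there is a set $E$ with $|E|\le|I_0|/2$ such that
\begin{equation}\label{eq:goal}
\sum_{I\subset I_0,\ |I|\ge\ell_0,\ I\not\subset E}\lambda_I(f_1,f_2,f_3)\lesssim L^\epsilon|I_0|.
\end{equation}
Indeed, one applies this to the maximal intervals of $\cI$, then to the maximal intervals that remain, and so on. We assume that the $f_j$ vanish outside $5I_0$. In the powers $L^C$ below, $C$ depends only on $n$.

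\emph{Step 1: trigonometric approximation.} Regard $f=(f_j(\cdot,w))_{j,w}$ as a Euclidean vector, so that $|f|^2\le3L^{n+2}$. Put $\mu=L^{-2n-2}$. For $R\in\cD$, let $[g]_R$ be the largest $\ell^3$ norm of the normalized Fourier coefficients on $R$ of a coordinate of $g$.

The initial stopping intervals are the intervals of $\cD$ of length $|I_0|$ in $I_0^*$. They inherit the remainder $f$. On a stopping interval $P$, remove from each coordinate of the inherited remainder its largest Fourier terms, as few as possible, so that the new remainder $\rho_P$ satisfies $[\rho_P]_P\le\mu/2$. Call the removed polynomial $g_P$. The children of $P$ are the maximal $R\subset P$ with $|R|\ge\ell_0$ and $[\rho_P]_R>\mu$. They inherit $\rho_P$. Thus
\[
f=\tau_P+\rho_P,\qquad\tau_P=\sum_{P'\supseteq P}g_{P'}.
\]
For noninitial $P$ we have $\av{g_P}_{2,P}\ge\mu/2$. Orthogonality gives $\sum_P|P|\av{g_P}_{2,P}^2\le\int|f|^2$, so
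\begin{equation}\label{eq:packing}
\sum_P|P|\lesssim\mu^{-2}L^{n+2}|I_0|.
\end{equation}

Put $e_P=\av{\rho_P}_{2,P}^2+\sum_{P'\supseteq P}\av{g_{P'}}_{2,P'}^2$. By orthogonality again, the sum of $|P'|e_{P'}$ over the children of $P$ is at most $|P|e_P$. Call $P$ \emph{tame} if $e_{P'}\le L^{n+3}$ for all stopping intervals $P'\supseteq P$. The other stopping intervals cover a set of measure $\lesssim|I_0|/L$.

Removing the $k$ largest terms from a sequence of $\ell^2$ norm $A$ leaves an $\ell^3$ norm at most $Ak^{-1/6}$. Hence a tame $P$ has at most $L^C$ ancestors, and the polynomials $g_{P'}$, $P'\supseteq P$, have in total at most $L^C$ terms, with coefficients at most $L^C$.

We record a consequence of $[g]_R\le\mu$ for scalar $g$. If $\alpha,\beta\in\{\pm\frac12,\pm1,\pm2\}$, then on any square of side $O(|R|)$,
\begin{equation}\label{eq:uniform}
\|(g\one_R)(\alpha x+\beta y)\|_{S^3}\lesssim\mu|R|.
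\end{equation}
Indeed, scale to $|R|=1$. The operator norm is $\lesssim\|\widehat{g\one_R}\|_\infty$ and the Hilbert--Schmidt norm is $\lesssim\|\widehat{g\one_R}\|_2$. Interpolate, and use the Plancherel--P\'olya inequality $\|\widehat{g\one_R}\|_{L^3(\R)}\lesssim[g]_R$.

\emph{Step 2: random signs.} Consider a tame $P$, a term $e^{i\xi t}$ of $g_P$, and $\xi'\in\{\xi/2,\xi,2\xi\}$. For each of the functions $\gamma=\frac12\cos\xi't$ and $\gamma=\frac12\sin\xi't$, attach to $P$ a total of $N_0$ signs $\sgn(\gamma(t)-\zeta)$. All the variables $\zeta$ are independent and uniform on $[-1,1]$, so each sign has mean $\gamma(t)$. Let $a(t)=a_P(t)$ be the vector of signs attached to $P$ and its ancestors.

Empirical averages give functions of $a(t)$ with mean $e^{\pm i\xi't}$, modulus at most $3$ and variance $O(1/N_0)$. Take $N_0=L^C$ large enough. Then for each coordinate $\tau$ of $\tau_P$ and $\alpha,\beta$ as above, there is a function $\tau^\circ$ with $|\tau^\circ|\le L^C$ such that
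\begin{equation}\label{eq:estimator}
\tau^\circ(a(t),a'(s))\text{ has mean }\tau(\alpha t+\beta s)\text{ and variance at most }\mu^2.
\end{equation}
Here $a'$ is an independent copy of $a$.

Let $N=L^C\ge L$ bound the length of every $a_P$. Let $\xi_i$ be the frequencies of its entries, with repetition, and put
\[
\Sigma_P=\Big\{\sum m_i\xi_i:m_i\in\{0,\pm1\}\Big\},\qquad
\eta_P(\ell)=\max_{\sigma\in\Sigma_P}\min\big(\ell|\sigma|,(\ell|\sigma|)^{-1}\big).
\]
The probability $\omega_a(t)$ that $a(t)=a$ is a product of factors $(1\pm\gamma(t))/2$. So $\omega_a\ge4^{-N}$, its frequencies lie in $\Sigma_P$, and the moduli of its coefficients sum to at most $1$.

Suppose $k$ positive elements of $\Sigma_P$ have successive ratios at least $2$. Their $2^k$ subset sums are distinct, and they lie in a set of cardinality at most $(2k+1)^N$. Thus $k\lesssim N^2$. So the numbers $\log|\sigma|$, $0\ne\sigma\in\Sigma_P$, are covered by $O(N^2)$ unit intervals. It follows that $\eta_P(\ell)>8^{-N}$ for only $O(N^3)$ triadic lengths, and that the sum of $\eta_P(\ell)$ over the other triadic lengths is $O(N^28^{-N})$.

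\emph{Step 3: good and bad intervals.} Consider $I\subset I_0$ with $|I|\ge\ell_0$. Call it \emph{regular} if $|I|>\ell_0$ and every stopping interval of length at least $|I|/3$ which meets $I^*$ contains $I^*$. In that case, let $P(I)$ be the smallest stopping interval containing $I^*$. If $P(I)$ is tame, put $\eta_I=\eta_{P(I)}(|I|)$; call $I$ \emph{good} if $\eta_I\le8^{-N}$, and \emph{bad} otherwise. Irregular intervals are also called bad.

An irregular interval either has length $\ell_0$, or lies within $O(|I|)$ of an endpoint of a stopping interval of length at least $|I|/3$. Therefore \eqref{eq:packing} and Step 2 give
\begin{equation}\label{eq:bad}
\sum_{I\text{ bad}}|I|\le L^C|I_0|,\qquad\sum_{I\text{ good}}\eta_I\one_I\le L^C8^{-N}.
\end{equation}

For good $I$, write $f_j=\tau_j+\rho_j$ using $P(I)$. Expanding $\rho_j=f_j-\tau_j$ shows that $\lambda_I(f_1,f_2,f_3)$ is at most
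\begin{equation}\label{eq:split}
\lambda_I(\rho_1,\rho_2,\rho_3)+\lambda_I(\tau_1,f_2,f_3)+\lambda_I(f_1,\tau_2,f_3)+\lambda_I(f_1,f_2,\tau_3)
\end{equation}
plus four terms containing at least two polynomials. In those terms, integrate first in the variable shared by two polynomials. Its frequencies lie in $\ell\Sigma_{P(I)}$, where $\ell=|I|$, and $|\hat h(\sigma)|\lesssim\min(|\sigma|,|\sigma|^{-1})$. So these terms are at most $L^C\eta_I|I|$, and their sum is $O(|I_0|)$.

\emph{Step 4: three remainders.} Sort the good intervals by $P=P(I)$ and by the number $\nu$ of children $P'$ of $P$ with $I^*\subset3P'^*$. Let $I_1\preceq I\preceq I_2$, with $I_1,I_2$ in one class. Then $I^*\subset P$.

No child $P'$ with $|P'|\ge|I|$ can meet $I^*$. Otherwise $I_1^*\subset3P'^*$, and the equality of the two counts forces $I_2^*\subset3P'^*$. Then $|P'|\ge|I_2|/3$, and regularity gives $I_2^*\subset P'$, contradicting $P(I_2)=P$.

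Thus $[\rho_P]_R\le\mu$ for every $R\subset I^*$ in $\cD$ of length $|I|$. By \eqref{eq:uniform}, Proposition \ref{prop:schatten} and \eqref{eq:lifted}, the class contributes $\lesssim\mu^3|\bigcup I^*|$ for each $w$. The union lies in $P\cap\{\sum_{P'}\one_{3P'^*}\ge\nu\}$, and these sets have total measure $O(|P|)$ as $\nu$ varies. By \eqref{eq:packing},
\[
\sum_{I\text{ good}}\lambda_I(\rho_1,\rho_2,\rho_3)\lesssim L^n\mu^3\sum_P|P|\lesssim|I_0|.
\]

\emph{Step 5: square functions.} We treat $\lambda_I(\tau_1,f_2,f_3)$, one coordinate $w$ at a time. Let $I$ be good, with length $\ell$. Freezing $z$ in the definition of $\Lambda_{c,\ell}$ gives
\begin{equation}\label{eq:freeze}
\lambda_I(\tau_1,f_2,f_3)\lesssim\ell\avg_{J,K}|B(J,K)|,\quad
B(J,K)=\ell^{-2}\!\iint\tau_1(2s-t)(h_Jf_2)(t)(h_Kf_3)(s)\,dtds.
\end{equation}
Here $J,K$ have length $\ell$, and their centers are independent and uniform in $3I$. Put $\hat J=27J$, so that $I\subset\hat J\subset I^*$. Using the signs of $P(I)$, define for $j=2,3$
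\[
d_{j,J}(a)=\frac{\int h_Jf_j\omega_a}{\int_{\hat J}\omega_a},\qquad
D_{j,I}(t)=\one_I(t)\avg_J\E|d_{j,J}(a(t))|,\qquad
S_j=\Big(\sum_{I\text{ good}}D_{j,I}^2\Big)^{1/2}.
\]
We claim that
\begin{equation}\label{eq:square}
\|S_j\|_{L^{p_j}(X_j)}\lesssim|I_0|^{1/p_j},\qquad
\sum_w\sum_{I\text{ good}}\avg_J\int_I\E|d_{j,J}(a(t))|^2dt\lesssim L^{n+2}|I_0|.
\end{equation}

Translate $\cD$ by $y$, uniform in $[0,27|I_0|)$. On the product of $\R$ with the probability space, let $\cG_\ell$ be generated by the translated intervals of length $\ell$ and, on each of them, by the signs attached to the tame stopping intervals containing it. These $\sigma$-algebras increase as $\ell$ decreases, and they do not depend on $w$.

Suppose $\hat J$ belongs to the translated grid. By regularity of $I$, the signs used on $\hat J$ are exactly $a_{P(I)}$. So $d_{j,J}(a(t))=\E(h_Jf_j\mid\cG_{27\ell})$ on $\hat J$. The function $h_J$ is $\cG_{\ell/3}$-measurable, and $|\E(h_J\mid\cG_{27\ell})|\lesssim4^N\eta_I$ by the properties of $\omega_a$. Hence
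\[
|d_{j,J}(a(t))|\le\E\Big(\big|\E(f_j\mid\cG_{\ell/3})-\E(f_j\mid\cG_{27\ell})\big|\ \Big|\ \cG_{27\ell}\Big)+O(L4^N\eta_I).
\]
For $t\in I$, the center of the translated interval of length $27\ell$ containing $t$ is uniform on an interval of length $27\ell$ containing $3I$. We may therefore bound $\avg_J$ by $9$ times the average in $y$. Minkowski's inequality and \eqref{eq:mart} now give \eqref{eq:square}. The error terms are harmless by \eqref{eq:bad}, since $L^C2^{-N}\lesssim1$.

For the term of \eqref{eq:split} with $\tau_2$, freeze $x$; one obtains \eqref{eq:freeze} with the indices $1$ and $2$ exchanged. For the term with $\tau_3$, freeze $y$. The kernel is then $\tau_3((s+t)/2)$, the intervals $J,K$ have length $2\ell$, and we dilate the random grid by $2$. The arguments in this step and the next are otherwise identical. In all, there are six square functions.

\emph{Step 6: reduction to bounded height.} Let $E$ be the union of the following sets:
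\begin{itemize}
\item the intervals $3P$, for stopping intervals $P$ which are not tame;
\item the set $\{\sum_{I\text{ bad}}\one_{3I^*}>L^C\}$;
\item the sets $\{M_{p_j}\|\Phi\|>C'\}$, where $\Phi$ is $f_j$ or a square function built from $f_j$.
\end{itemize}
For large $C,C'$, we have $|E|\le|I_0|/2$. Put
\[
\cT=\{I\subset I_0:|I|\ge\ell_0,\ 3I^*\not\subset E\}.
\]
It contains the intervals in \eqref{eq:goal}, and each of its members is good or bad.

Let $\mathcal B$ consist of the bad members of $\cT$ and of the intervals outside $\cT$ whose parent is in $\cT$. Chains of the first kind have at most $L^C$ elements. Chains of the second kind have at most two: if $I\preceq I'$ and $|I|\le|I'|/9$, the parent $I^+$ of $I$ satisfies $3(I^+)^*\subset3I'^*\subset E$. So $\mathcal B$ has height at most $L^C$. The $f_j$ and their square functions have sizes $O(1)$ on $\mathcal B$. By Proposition \ref{prop:height}, the bad members of $\cT$ contribute $\lesssim L^\epsilon|I_0|$.

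Each good $I\in\cT$ is partitioned by the family $\mathcal B(I)\subset\mathcal B$ of its maximal subintervals which are not good members of $\cT$. Fix $I'\in\mathcal B(I)$. The intervals from the parent of $I'$ up to $I$ are good, and by regularity they share the same $P$. Thus each $\sigma\in\Sigma_P$ satisfies either $|I||\sigma|\le8^{-N}$ or $3|I'||\sigma|\ge8^N$. It follows that
\begin{equation}\label{eq:laws}
\av{\omega_a}_{1,\hat J}=(1+O(2^{-N}))\av{\omega_a}_{1,I'},
\end{equation}
and likewise for $\hat K$. By \eqref{eq:estimator}, we have the identity
\[
B(J,K)=27^2\sum_{a,a'}\tau^\circ(a,a')\,d_{2,J}(a)\,d_{3,K}(a')\av{\omega_a}_{1,\hat J}\av{\omega_{a'}}_{1,\hat K}.
\]
We make three replacements. First use \eqref{eq:laws} to turn the sum into an expectation and an average over $(t,s)\in I'\times I'$. Next use \eqref{eq:estimator} to replace $\tau^\circ(a(t),a'(s))$ by $\tau_1(2s-t)$. Finally replace $\tau_1$ by $f_1$; the difference has normalized operator norm $O(\mu)$ by \eqref{eq:uniform}, because the parent of $I'$ is good. By Cauchy--Schwarz, the result is
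\begin{multline*}
|I'||B(J,K)|\lesssim\frac1{|I'|}\iint_{I'\times I'}|f_1(2s-t)|\,\E|d_{2,J}(a(t))|\,\E|d_{3,K}(a(s))|\,dtds\\
+\mu\int_{I'}\E\big(|d_{2,J}(a(t))|^2+|d_{3,K}(a(t))|^2\big)dt.
\end{multline*}
Average in $J,K$, and sum over $I'$, $I$ and $w$. By \eqref{eq:square}, the second line contributes $O(|I_0|)$. In the first line, use
\[
D_{2,I}(t)D_{3,I}(s)\le\Big(\frac{D_{2,I}^2}{S_2^2}(t)+\frac{D_{3,I}^2}{S_3^2}(s)\Big)S_2(t)S_3(s),
\]
with $0/0=0$. Put $c_{j,I'}=\one_{I'}\sum_{I:\,I'\in\mathcal B(I)}D_{j,I}^2/S_j^2$, so that $\sum_{I'}c_{j,I'}\le1$. We obtain
\[
\sum_{I\in\cT\text{ good}}\lambda_I(\tau_1,f_2,f_3)\lesssim|I_0|+\sum_{I'\in\mathcal B}\big(\pi_{I'}(f_1,c_{2,I'}S_2,S_3)+\pi_{I'}(f_1,S_2,c_{3,I'}S_3)\big).
\]
This is $\lesssim L^\epsilon|I_0|$ by Proposition \ref{prop:height}, and \eqref{eq:goal} follows.
\end{proof}

\section{Arbitrary dimensions and the proof of Theorem \ref{thm:sparse}}\label{sec:dim}

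Now assume $1<r_j^i\le\infty$. For $0\le k\le n$, let $\cR(k)$ be the statement that \eqref{eq:local} holds whenever $|\mathcal W_1|,\dots,|\mathcal W_k|\le L$. Proposition \ref{prop:scales} is $\cR(n)$. By Lemma \ref{lem:sparse}, $\cR(0)$ implies Theorem \ref{thm:sparse}. It remains to prove the following.

\begin{proposition}
For $1\le k\le n$, $\cR(k)$ implies $\cR(k-1)$.
\end{proposition}

\begin{proof}
Write $r_j=r_j^k$, $v=(w_1,\dots,w_{k-1})$ and $i=w_k$. Let $Y_j$ be the space formed by the levels after $k$, and let $f_j^{v,i}$ be the $Y_j$-valued components of $f_j$. Choose $\theta<1$ and an admissible $\vec q$ with $q_j<\theta r_j$.

Taking the first $k$ index sets to be singletons in $\cR(k)$, we get \eqref{eq:local} for the $Y_j$, with exponents $\vec q$ and $L=2$. By \eqref{eq:sparse} and the maximal theorem, also
\begin{equation}\label{eq:inner}
\sum_{I\in\cD}\lambda_I(g_1,g_2,g_3)\lesssim\prod_j\|g_j\|_{L^{r_j}(Y_j)}.
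\end{equation}
By Lemma \ref{lem:restricted}, assume $\|f_j\|\le L\one_{5I_0}$ and $\size_\cI^{p_j}\|f_j\|\le1$. The constants $C,c>0$ below may depend on $n$ and the exponents, but not on $\epsilon$. At most one $r_j$ is infinite.

\emph{Step 1: decomposition.} Put $\rho_{v,i}=\sum_{j:\,r_j<\infty}\|f_j^{v,i}\|_{Y_j}^{r_j}$, so that $\sum_{v,i}\rho_{v,i}\le L^C\one_{5I_0}$. For each $(v,i)$ with $\rho_{v,i}\ne0$, sort the intervals $I\in\cI$ by the number $t\in2^{\mathbb Z}$ with
\[
t<\size^\theta_{\{I\}}\rho_{v,i}\le2t.
\]
For each class, take the union of the interiors of the $5I$, and divide the class according to the components $O$ of this union. This gives collections $\cI_\alpha$, indexed by $\alpha=(v,i,t,O)$. Since $M_\theta\rho_{v,i}\gtrsim t$ on $O$, the Fefferman--Stein inequality gives
\begin{equation}\label{eq:count}
\int\Big(\sum_\alpha t\one_O\Big)^b\lesssim\int\Big(\sum_{v,i}M_\theta\rho_{v,i}\Big)^b\lesssim L^C|I_0|,\qquad b=1,2.
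\end{equation}

Let $f_{j,\alpha}=f_j^{v,i}\one_O\one_{\{t/N\le\rho_{v,i}\le Nt\}}$, omitting the last factor if $r_j=\infty$. For finite $r_j$, the $q_j$-size of $f_j^{v,i}$ on $\cI_\alpha$ is $\lesssim t^{1/r_j}$. Since $q_j<\theta r_j$, the part removed by the last factor has $q_j$-size $\lesssim N^{-c}t^{1/r_j}$. Apply the local estimate for the $Y_j$ on the maximal intervals of $\cI_\alpha$. It gives
\[
b_\alpha:=\sum_{I\in\cI_\alpha}\lambda_I(f_{1,\alpha},f_{2,\alpha},f_{3,\alpha})\lesssim Lt|O|,
\]
and the removed parts contribute $\lesssim LN^{-c}t|O|$. Taking $N=L^C$ large and using \eqref{eq:count}, we are reduced to proving $\sum b_\alpha\lesssim L^\epsilon|I_0|$.

\emph{Step 2: sampling.} Let $\Theta$ be a large integer. Take $\nu_\alpha$ copies of $\alpha$, where the $\nu_\alpha$ are independent Poisson variables with means $\Theta t$. Each copy carries the functions $(\Theta t)^{-1/r_j}f_{j,\alpha}$ and the collection $\cI_\alpha$. Its contribution is $b_\alpha/(\Theta t)\lesssim L|O|/\Theta$, and the expected total is $\sum b_\alpha$. We modify the sample twice.

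First, put $W=\sum\nu_\alpha\one_O$, and discard the copies with $O\subset\{W>\Theta^2\}$. By \eqref{eq:count}, the expected loss is
\[
\lesssim L\Theta^{-3}\,\E\int W^2\lesssim L^C\Theta^{-1}|I_0|.
\]
The remaining intervals $O$ overlap at most $2\Theta^2$ times. Indeed, one that meets a component of $\{W>\Theta^2\}$ contains an endpoint of that component.

Second, for finite $r_j$, let $Z_{j,v}(x)=\sum\nu_\alpha(\Theta t)^{-1}\|f_{j,\alpha}(x)\|^{r_j}$, summed over the $\alpha$ with given $v$. Its mean $m$ and variance satisfy
\[
m\lesssim\log N\sum_i\|f_j^{v,i}(x)\|^{r_j},\qquad\operatorname{Var}Z_{j,v}\le Nm/\Theta.
\]
Put $\delta=L^{-nr_j}$. Where $Z_{j,v}>m+\delta$, set the $j$-th function of every copy with this $v$ equal to zero. Chebyshev's inequality gives
\[
\E\,Z_{j,v}\one_{\{Z_{j,v}>m+\delta\}}\le(m\delta^{-2}+\delta^{-1})\operatorname{Var}Z_{j,v}\lesssim L^C\Theta^{-1}\one_{5I_0}.
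\]
Apply \eqref{eq:inner} to each copy, and then H\"older's inequality over the copies and the probability space. The expected loss is $\lesssim L^C\Theta^{-c}|I_0|$. Both losses are $O(|I_0|)$ if $\Theta\sim L^C$ is large enough.

\emph{Step 3: a new index set.} Intervals which overlap at most $2\Theta^2$ times can be divided into $2\Theta^2$ families of disjoint intervals. For each $v$, add up the functions of the copies within each family. This gives functions $\tilde f_j$ whose $k$-th index set has $2\Theta^2$ elements. By the second modification,
\[
\|\tilde f_j\|\lesssim(\log L)\|f_j\|+1.
\]
Since $\lambda_I$ depends only on the restrictions to $4I\subset O$, the total of the modified sample is at most $\sum_{I\in\cI}\lambda_I(\tilde f_1,\tilde f_2,\tilde f_3)$. By $\cR(k)$, with $2\Theta^2$ in place of $L$, this is $\lesssim L^\epsilon|I_0|$ for every realization. Taking expectations finishes the proof.
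\end{proof}

\section{Quasi-Banach valued inequalities and the proof of Theorem \ref{thm:main}}\label{sec:quasi}

Write $a_i=1/r_1^i$, $b_i=1/r_2^i$ and $c_i=a_i+b_i$.

\subsection{Split tuples}
Call a tuple satisfying \eqref{eq:holder} \emph{split} if, for some $0\le m\le n$,
\begin{equation}\label{eq:splittuple}
c_i\le1\quad(i>m),\qquad\max_{i\le m}a_i+\max_{i\le m}b_i+\max_{i\le m}(1-c_i)_+<2.
\end{equation}

\begin{proposition}\label{prop:split}
The estimate \eqref{eq:vv} holds for split tuples.
\end{proposition}

\begin{proof}
Let $F,G,T$ be the norms of $f,g,BHT(f,g)$ in the variables $w_{m+1},\dots,w_n$. Choose an admissible $\vec p$ and $1<\sigma<p_3'$ such that
\[
a_i<1/p_1,\qquad b_i<1/p_2,\qquad1/\sigma<c_i\qquad(i\le m).
\]
For fixed $w_1,\dots,w_m$, Theorem \ref{thm:sparse}, in the form given by Lemma \ref{lem:sparse}, yields
\begin{equation}\label{eq:dom}
\int T\varphi\lesssim\int M_{\vec p}(F,G,\varphi)\qquad\text{for all }\varphi\ge0.
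\end{equation}
Let $\mathbf X$ and $\mathbf Z$ be the spaces in $(x,w_1,\dots,w_m)$ with reciprocal exponents $c_i$ and $c_i-1/\sigma$. Put $\Phi=\sup_{I\ni x}\av F_{p_1,I}\av G_{p_2,I}$. Factor $\Phi=\Phi_0W_0$ with $\|\Phi_0\|_\sigma\|W_0\|_{\mathbf Z}=\|\Phi\|_{\mathbf X}$, where $\|\cdot\|_\sigma$ is taken in all variables. We may omit the indices for which $\Phi\equiv0$; for the others, $\Phi>0$.

Put $W=M_{1/4}W_0$, so that $\|W\|_{\mathbf Z}\lesssim\|W_0\|_{\mathbf Z}$. On each interval $I$,
\[
\av F_{p_1,I}\av G_{p_2,I}\le\inf_I\Phi\le\av{\Phi_0}_{1,I}\av{W_0}_{1/4,I}\le\av{\Phi_0}_{1,I}\inf_IW.
\]
Hence $M_{\vec p}(F,G,\varphi/W)\le M_1\Phi_0\cdot M_{p_3}\varphi$. Since $\sigma'>p_3$, duality and \eqref{eq:dom} give $\|T/W\|_\sigma\lesssim\|\Phi_0\|_\sigma$. Therefore
\[
\|T\|_{\mathbf X}\le\|T/W\|_\sigma\|W\|_{\mathbf Z}\lesssim\|\Phi\|_{\mathbf X},
\]
and Lemma \ref{lem:max} completes the proof.
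\end{proof}

\subsection{Sufficiency}
By Propositions \ref{prop:interp} and \ref{prop:split}, it suffices to write a tuple satisfying \eqref{eq:sharp} as a convex combination of split tuples.

Let $\alpha_i=1/2$ if $a_i>0$, and $\alpha_i=0$ otherwise. Define $\beta_i$ from $b_i$ in the same way. For small $\delta>0$,
\[
(a_i,b_i)=(1-\delta)(a_i',b_i')+\delta(\alpha_i,\beta_i),
\]
where the primed tuple still satisfies \eqref{eq:holder} and \eqref{eq:sharp}. For $0<t<1$, define
\[
e_i(t)=\begin{cases}
(0,0),&c_i'\le1,\ t<1-c_i',\\
(a_i',b_i')/c_i',&c_i'\le1,\ t\ge1-c_i',\\
(1-b_i',1-a_i')/(2-c_i'),&c_i'>1,\ t\le2-c_i',\\
(1,1),&c_i'>1,\ t>2-c_i'.
\end{cases}
\]
Then $\int_0^1e_i=(a_i',b_i')$. In the two middle cases, the coordinates of $e_i(t)$ sum to $1$. If $i<j$, we cannot have both $e_i(t)=(0,0)$ and $e_j(t)=(1,1)$, since this would give $c_j'>1+c_i'$.

The finitely many tuples $((1-\delta)e_i(t)+\delta(\alpha_i,\beta_i))_i$ satisfy \eqref{eq:holder}, and we check that they are split. If $(1,1)$ does not occur among the $e_i(t)$, take $m=0$. Otherwise let $m$ be its last position. Then $(0,0)$ does not occur up to $m$, so the sum in \eqref{eq:splittuple} is at most $2(1-\delta/2)+\delta/2<2$. This proves sufficiency.

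\subsection{Necessity}
Suppose that $c_j\ge1+c_i$ for some $i<j$. For $1\le k\le N$, put
\[
f_k=k^{-a_i}\one_{[-k-1/2,-k+1/2)},\qquad g_k=k^{-b_i}\one_{[k-1/2,k+1/2)}.
\]
For $|x|\le1/4$, we have $BHT(f_k,g_k)(x)\gtrsim k^{-1-c_i}\ge k^{-c_j}$. Hence
\[
\|(BHT(f_k,g_k)(x))_k\|_{\ell^{r^j}}\gtrsim(\log N)^{c_j}.
\]
Take $w_j=k$, and let all index sets other than those of levels $i,j$ be singletons. If $i=0$, the product of the input norms is $\lesssim(\log N)^{c_0}$, so \eqref{eq:vv} fails.

If $i\ge1$, use $f_k(x-w_i/4)$ and $g_k(x-w_i/4)$, where $w_i\in\mathbb Z$ and $|w_i|\le4N$. These vanish for $|x|>3N$, and their inner norms are everywhere $\lesssim(\log N)^{a_i}$ and $\lesssim(\log N)^{b_i}$. The inner norm of the output is $\gtrsim(\log N)^{c_j}$ for $|x|\le N$. So \eqref{eq:vv} would give $(\log N)^{c_j}\lesssim(\log N)^{c_i}$, which is false. Theorem \ref{thm:main} is proved. \qed

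\section{Mixed norm estimates for $BHT\otimes\Pi$}\label{sec:mixed}

By a classical paraproduct we mean a finite sum $\Pi(f,g)=\sum_k\varepsilon_k(f*\varphi_k)(g*\psi_k)$, with $|\varepsilon_k|\le1$ and bounds uniform in the coefficients. Here $\varphi_k=2^k\varphi(2^k\cdot)$, and likewise for $\psi$. We assume that $\hat\varphi,\hat\psi\in C_c^\infty$, and that at least two of the sets $\operatorname{supp}\hat\varphi$, $\operatorname{supp}\hat\psi$ and $\operatorname{supp}\hat\varphi+\operatorname{supp}\hat\psi$ avoid the origin.

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
For sufficiency we follow \cite[Section 7]{BM2}. Write $BHT\otimes\Pi(f,g)=\sum\varepsilon_k\Phi_k$, where $\Phi_k=BHT_x(f*_y\varphi_k,g*_y\psi_k)$. Apply Theorem \ref{thm:main} with the variables $x,y,k$ in this order.

If the first two supports avoid the origin, use $\ell^2\times\ell^2\to\ell^1$ in $k$. Otherwise $\Phi_k$ has frequencies of size about $2^k$ in $y$. Then the standard inequality $\|\sum\varepsilon_k\Phi_k\|_{L_y^{s_2}}\lesssim\|(\sum|\Phi_k|^2)^{1/2}\|_{L_y^{s_2}}$ holds for all $0<s_2<\infty$, and we use $\ell^\infty\times\ell^2\to\ell^2$ or $\ell^2\times\ell^\infty\to\ell^2$. In each case \eqref{eq:sharp} reduces to $1/s_2<1+1/s_1$. The maximal and Littlewood--Paley inequalities in $y$ finish the estimate.

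Conversely, for functions with compact spectrum away from $0$, the pointwise product is a sum of three classical paraproducts. By density, the estimates for all $BHT\otimes\Pi$ imply \eqref{eq:vv} with $n=1$ and $\mathcal W_1=\R$. This space contains the counterexample of Section \ref{sec:quasi}, so $1/s_2<1+1/s_1$.
\end{proof}

\section{Proof of Proposition \ref{prop:interp}}\label{sec:interp}

Take two tuples for which \eqref{eq:vv} holds, and $0<\theta<1$. Let $f,g$ be step functions of norm $1$ in the intermediate spaces. Factor $|f|=A_0^{1-\theta}A_1^\theta$, where $A_0,A_1$ are step functions of norm at most $1$ in the endpoint spaces. Put $f_z=(f/|f|)A_0^{1-z}A_1^z$ on the support of $f$, and define $g_z$ likewise.

For almost every $(x,w)$, the function $T_z=BHT(f_z,g_z)(x,w)$ is bounded and analytic in the strip $0\le\operatorname{Re}z\le1$. Subharmonicity of $\log|T_z|$ and Jensen's inequality give probability measures $\mu_0,\mu_1$, depending only on $\theta$, such that
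\[
|T_\theta|\le\Big(\int|T_{iy}|^{1/2}d\mu_0(y)\Big)^{2(1-\theta)}\Big(\int|T_{1+iy}|^{1/2}d\mu_1(y)\Big)^{2\theta}.
\]
All target exponents exceed $1/2$. So the inequalities of H\"older and Minkowski, followed by the two endpoint estimates, bound the norm of $T_\theta=BHT(f,g)$. \qed

\end{document}
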